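# Finite generation of cohomology for connected graded Hopf algebras and for braided categories with the Chevalley property

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Etingof–Ostrik finite generation conjecture, in positive characteristic, for all integral braided finite tensor categories with the Chevalley property. We deduce that every finite-dimensional connected graded Hopf algebra has finitely generated cohomology, which Wilkerson proved in 1981 assuming cocommutativity. We also show that finite generation is preserved by central extensions of Hopf algebras. The proofs replace Steenrod operations by the operad structure on Hochschild cochains.

## 1. Introduction

A finite tensor category has *finitely generated cohomology* (fgc) if $\mathrm{Ext}^*(\mathbf 1,M)$ is a Noetherian module over $\mathrm{Ext}^*(\mathbf 1,\mathbf 1)$ for every object $M$. The graded-commutative algebra $\mathrm{Ext}^*(\mathbf 1,\mathbf 1)$ is then finitely generated. Etingof and Ostrik conjectured that every finite tensor category has fgc [EO, Conjecture 2.18]. The conjecture is open, even for Hopf algebras [Be].

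### Previous results

In characteristic $p>0$, the main known cases are:

- finite groups (Golod [Go], Venkov, Evens), and connected graded **cocommutative** Hopf algebras (Wilkerson [Wi]);
- finite group schemes [FS] and supergroup schemes [Dr], hence integral **symmetric** categories with the Chevalley property when $p>2$ [EG1];
- doubles of finite group schemes [Ne] and quasi-split abelian extensions [AN];
- Hopf algebras admitting suitable deformations of finite global dimension [NP, AJ+];
- higher Verlinde categories [BE], categories of finite representation type [Be], and some Hopf algebras of dimension $p^3$ [NWW1, ESW].

The general results of [NWW2] on filtered algebras and crossed products assume that a spectral sequence collapses. In characteristic $0$, the conjecture holds for pointed Hopf algebras over abelian groups [AAPW].

Andruskiewitsch and Natale ask whether an extension $K\to H\to L$ has fgc whenever $K$ and $L$ do [AN, Question 1.1]. They note that this holds when $K$ is semisimple.

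### New results

A tensor category has the *Chevalley property* if tensor products of simple objects are semisimple. It is *integral* if the Frobenius–Perron dimensions of its objects are integers.

**Theorem A.** *Over an algebraically closed field of characteristic $p>0$, every integral braided finite tensor category with the Chevalley property has fgc.*

This includes all pointed braided finite tensor categories. It also includes all finite-dimensional quasitriangular Hopf algebras whose radical is a Hopf ideal.

**Theorem B.** *Let $H$ be a finite-dimensional Hopf algebra or Hopf superalgebra over any field, with $H$ and $H^*$ local. Then $H$ has fgc. In particular, every finite-dimensional connected graded Hopf algebra has fgc.*

No commutativity, cocommutativity or braiding is assumed here.

**Theorem C.** *Let $K$ be a central Hopf subalgebra of a finite-dimensional Hopf algebra $H$ over an algebraically closed field. If $H/K^+H$ has fgc, then so does $H$.*

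This answers the Andruskiewitsch–Natale question for all central extensions.

All three theorems rest on a result about arbitrary algebras. It concerns the finiteness condition (Fg) of [EHSST], recalled in §2.

**Theorem D.** *Let $R$ be a finite-dimensional algebra or superalgebra over an algebraically closed field $k$ of characteristic $p>0$. Suppose $R$ is free over a supercentral local subalgebra $(Z,\mathfrak m)$ which is either*

1. *a purely even complete intersection, or*
2. *$k[z]/(z^2)$ with $z$ odd.*

*If $\bar R=R/\mathfrak mR$ satisfies (Fg), then so does $R$.*

We do not settle the full conjecture, or the extension question for noncentral $K$.

### Method

The classical proof for central extensions combines Golod's ascending chain argument with Kudo's transgression theorem [Go, Wi]. It uses Steenrod operations, which come from cocommutativity.

We use instead the guiding idea of Menichi [Me], which builds on work of Gerstenhaber–Schack and Farinati–Solotar. Cochains form the endomorphism operad of a monoid in a monoidal category, and forgetting structure gives a *characteristic map* of operads into the Hochschild complex. We apply this twice. The characteristic map of a tensor category moves the problem to Hochschild cohomology. The characteristic map of the monoid $R$ in $Z$-modules then provides a suboperad, whose compositions yield a transgression theorem with no commutativity hypothesis.

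### Conventions

Until §5, $k$ is algebraically closed of characteristic $p>0$. We use the Koszul sign rule, and $[\,,]$ is the supercommutator. If $p=2$, all algebras are purely even.

Over a superalgebra, $\mathrm{Hom}$ and $\mathrm{Ext}$ include maps of both parities. The *parity* of a cochain is its internal parity plus its cohomological degree. We call a cochain *strictly even* if it is even and has even degree.

## 2. The characteristic map and transgression

Say that $R$ satisfies **(Fg)** if finitely many strictly even classes of positive degree in $HH^*(R)$ generate an algebra $P$ such that $HH^*(R,X)$ is a finite $P$-module for every finite-dimensional bimodule $X$.

Put $S=R/\mathrm{rad}\,R$. It suffices to check that
$$HH^*(R,\mathrm{End}_kS)=\mathrm{Ext}^*_R(S,S)$$
is finite over $P$. Indeed, up to parity shift, every simple bimodule is a summand of $\mathrm{End}_kS$.

We say that $R$ *presents* a finite tensor category $\mathcal C$ in either of two situations:

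- $R$ is an ordinary algebra and $\mathcal C\simeq R\text{-mod}$.
- $\mathcal C$ contains $\mathrm{sVec}$, with odd line $\Pi$, and $\mathcal C$ is equivalent to the category of $R$-supermodules as a left $\mathrm{sVec}$-module category.

Such an $R$ exists in each situation. For a projective generator $Q$, take the opposite of $\mathrm{End}(Q)$, or of $\mathrm{End}(Q)\oplus\mathrm{Hom}(Q,\Pi\otimes Q)$.

**Lemma 1.** *If $R$ presents $\mathcal C$, then $\mathcal C$ has fgc if and only if $R$ satisfies (Fg).*

For ordinary algebras this is due to Bergh [Be].

*Proof.* The assignment $X\mapsto(-\otimes X)$ is an exact functor from $\mathcal C$ to $R$-bimodules sending $\mathbf 1$ to $R$. It induces the characteristic map
$$\chi:\mathrm{Ext}^*_{\mathcal C}(\mathbf 1,\mathbf 1)\to HH^*(R),$$
and $\chi(x)$ acts on $M$ as $1_M\otimes x$. By rigidity, $\mathrm{Ext}^*_{\mathcal C}(M,N)\cong\mathrm{Ext}^*_{\mathcal C}(\mathbf 1,M^\vee\otimes N)$ compatibly with this action, where $M^\vee$ is the appropriate dual. So fgc implies (Fg).

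Conversely, $P$ acts on $\mathrm{Ext}^*_{\mathcal C}(\mathbf 1,M)$ through $\mathrm{Ext}^*_{\mathcal C}(\mathbf 1,\mathbf 1)$. A module that is Noetherian over $P$ is therefore Noetherian over that ring. ∎

### Hochschild cochains

The following description lets the sign rule handle all signs. Let $\Omega$ be the tensor algebra on $R^*$, with $R^*$ placed in degree $1$. Let $\omega\in\Omega^1\otimes R$ be the canonical element, which is odd. Derivations of $\Omega$ act on $\Omega\otimes R$ through the first factor. Such a derivation is determined by its value on $\omega$, and that value may be chosen freely.

Let $d$ be the derivation with $d\omega=-\omega^2$. The Hochschild complex, with its cup product, is the dg algebra
$$C=\Omega\otimes R,\qquad \delta=d+[\omega,-].$$

For homogeneous $c\in C$, let $\rho_c$ be the derivation of $\Omega$ with $\rho_c\omega=c$. It has parity $|c|+1$. In operadic terms,
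$$\rho_c(a)=\sum_i\pm\,a\circ_i c.$$
Evaluating on $\omega$ gives $[d,\rho_c]\omega=dc+[\omega,c]=\delta c$. If $c$ is a cocycle, it follows that $[d,\rho_c]=0$, and hence
$$[\rho_c,\delta]=[\rho_c,\mathrm{ad}\,\omega]=\mathrm{ad}\,c.\tag{1}$$
In particular, a dg subalgebra of $C$ that is closed under $(a,c)\mapsto\rho_c(a)$ has supercommutative cohomology.

**Lemma 2 (transgression).** *Let $y\in C$ be homogeneous and even. Put $\tau=\delta y$ and $\rho=\rho_\tau$. For every power $q$ of $p$, there is an even cochain $Y_q$ of degree $q\deg y$ such that*
$$\delta Y_q=\rho^{\,q-1}(\tau),\qquad Y_q\equiv y^q \pmod J,$$
*where $J$ is the two-sided ideal of $C$ generated by $\rho(C)$.*

*Proof.* The derivation $\rho$ is even, of degree $\deg y$. Form the Ore extension $C[\theta]$, with $\theta$ even of that degree and
$$\theta a-a\theta=\rho(a)\qquad(a\in C).$$
Extend $\delta$ as a derivation by setting $\delta\theta=-\tau$. This respects the relations, because by (1)
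$$\delta(\theta a-a\theta)=-[\tau,a]+\rho(\delta a)=\delta\rho(a).$$

Put $Y_q=(\theta+y)^q-\theta^q$. We show by induction that $Y_q\in C$, starting from $Y_1=y$. By Jacobson's formula,
$$Y_{pq}=(\theta^q+Y_q)^p-\theta^{pq}$$
equals $Y_q^p$ plus a linear combination of iterated commutators of $\theta^q$ and $Y_q$. These commutators lie in $C$, since $\mathrm{ad}(\theta^q)=\rho^q$ on $C$.

Since $\delta(\theta+y)=0$, we have
$$\delta Y_q=-\delta(\theta^q)=\sum_{i=0}^{q-1}\theta^i\tau\theta^{q-1-i}=(\mathrm{ad}\,\theta)^{q-1}(\tau)=\rho^{q-1}(\tau).$$
The third equality uses the identity $(s-t)^{q-1}=\sum_i s^it^{q-1-i}$ in $\mathbb F_p[s,t]$. Finally, $\theta$ is central modulo $J$, so $Y_q\equiv y^q$. ∎

The expression $\rho^{p-1}(\tau)$ is the restricted power operation on Hochschild cochains; compare [Tu].

## 3. Proofs of Theorems D and C

Fix a homogeneous $Z$-basis of $R$ containing $1$. Let $B\subset C$ consist of the normalized $Z$-multilinear cochains. This is the normalized complex of the endomorphism operad of $R$ in $Z$-modules. It is a dg subalgebra closed under $(a,c)\mapsto\rho_c(a)$, so $H(B)$ is supercommutative. Moreover, $B$ is free over $Z$, and $\bar B=B/\mathfrak mB$ is the normalized Hochschild complex of $\bar R$.

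Let $r:C\to C^*(Z,R)$ be restriction of arguments, a map of dg algebras. A normalized $Z$-multilinear cochain vanishes whenever an argument lies in $Z$. Therefore
$$r(B^{>0})=0,\qquad r\circ\rho_\tau=0\quad\text{for }\tau\in B^{>0}.\tag{2}$$

### Step 1. The ring $H(B)$ is Noetherian

Let $u\in B$ be even, with $\delta u\in\mathfrak m^jB$ for some $j\ge1$. Consider the complex
$$\mathfrak m^jB/\mathfrak m^{j+1}B=(\mathfrak m^j/\mathfrak m^{j+1})\otimes\bar B.$$
Since $HH^*(\bar R)$ is supercommutative, the class of $\delta(u^p)=\sum_i u^i(\delta u)u^{p-1-i}$ in its cohomology is $p\,\bar u^{p-1}[\delta u]=0$. So there is $v\in\mathfrak m^jB$ with $\delta(u^p-v)\in\mathfrak m^{j+1}B$. As $\mathfrak m$ is nilpotent, iteration shows that every even class of $HH^*(\bar R)$ has a power that lifts to $H(B)$.

Apply this to the classes given by (Fg) for $\bar R$. We obtain a polynomial ring $P$, on finitely many strictly even generators of positive degree, and a map $P\to H(B)$. Every $HH^*(\bar R,X)$ is finite over $P$. The finite filtration $\mathfrak m^jB$ then shows that $H(B)$ is finite over $P$.

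### Step 2. Cochains with coboundary in $B$

We construct even cochains $y_1,\dots,y_c$ of positive degree with the following properties:

- $\delta y_j\in B$;
- $r(y_j)$ takes values in $Z$;
- $\mathrm{Ext}^*_Z(k,k)$ is finite over the algebra generated by the classes $\eta_j$ of $r(y_j)\bmod\mathfrak m$.

*Case 1.* Write $Z=Q/I$, where $Q$ is a power series ring and $I$ is generated by a regular sequence $f_1,\dots,f_c$. Choose a linear section $s:Z\to Q/I^2$ with $s(1)=1$. Lifting the structure constants of $R$ by $s$ gives a unital, possibly nonassociative, algebra $\tilde R$ that is free over $Q/I^2$. Extend $s$ coordinatewise to a map $R\to\tilde R$.

Since $I/I^2$ is $Z$-free on the $f_j$, we can define $2$-cochains $y_j$ by
$$s(a)s(b)-s(ab)=\sum_jf_j\,y_j(a,b).$$
The associator of $s(a),s(b),s(e)$ in $\tilde R$ is then
$$\sum_jf_j\bigl(y_j(ab,e)+y_j(a,b)e-y_j(a,be)-a\,y_j(b,e)\bigr).$$
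The associator is trilinear over $Q/I^2$, and it vanishes if an argument is $1$ or lies in $I\tilde R$. Hence $\delta y_j\in B$.

The $r(y_j)$ are the cocycles of the extension $Q/I^2\to Z$. Up to sign, the $\eta_j$ are therefore the cohomology operators of the complete intersection $Z$. Gulliksen's theorem says that $\mathrm{Ext}^*_Z(k,k)$ is finite over them [Gu], [SS, §7].

*Case 2.* Take $c=1$. For each basis element $e$, set $y(e)=0$ and $y(ze)=e$. This cochain has degree $1$ and is internally odd, so it is even. It satisfies $y(za)=a-zy(a)$. Up to the standard signs, its coboundary is
$$\varphi(a,b)=y(ab)-y(a)b-(-1)^{|a|}a\,y(b).$$
This is normalized, and substitution gives
$$\varphi(za,b)=-z\varphi(a,b),\qquad\varphi(a,zb)=-(-1)^{|a|}z\varphi(a,b).$$
These identities express $Z$-bilinearity for an odd map, so $\delta y\in B$. Finally, $\mathrm{Ext}^*_Z(k,k)=k[\eta_1]$.

### Step 3. Cocycles on $R$

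Fix $y=y_j$ and apply Lemma 2. The cocycles $\tau_q=\rho^{q-1}(\tau)$, for $q=1,p,p^2,\dots$, all lie in $B$. By Step 1, their classes generate a finite $P$-submodule of $H(B)$. So for some $q$,
$$\tau_q=\sum_{q'<q}a_{q'}\tau_{q'}+\delta w,$$
where the $a_{q'}\in B^{>0}$ are even cocycles and $w\in B^{>0}$. Consequently
$$Y_q-\sum_{q'<q}a_{q'}Y_{q'}-w$$
is a cocycle in $C$. By (2), its restriction to $Z$ is $r(y)^q$.

Let $\zeta_j\in HH^*(R)$ be the class of its square. This class is strictly even. Since $Z$ acts on $S=R/\mathrm{rad}\,R$ by scalars, $\zeta_j$ acts on
$$\mathrm{Ext}^*_R(\bar R,S)=\mathrm{Ext}^*_Z(k,S)=\mathrm{Ext}^*_Z(k,k)\otimes S$$
as a power of $\eta_j$. The first equality uses the freeness of $R$ over $Z$. Thus $\mathrm{Ext}^*_R(\bar R,S)$ is finite over $k[\zeta_1,\dots,\zeta_c]$.

### Step 4. Finiteness

Let $T=P[\zeta_1,\dots,\zeta_c]$, acting on Ext groups through $HH^*(R)$. Define Koszul objects in the derived category of $R$ by
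$$N_0=S,\qquad N_j=\mathrm{cone}\bigl(\zeta_j:N_{j-1}\to N_{j-1}[\deg\zeta_j]\bigr).$$
For a module $M$, write $E_j(M)=\mathrm{Ext}^*_R(M,N_j)$. Up to degree shifts, there are exact sequences of $T$-modules
$$0\to E_{j-1}(M)/\zeta_jE_{j-1}(M)\to E_j(M)\to\ker\bigl(\zeta_j|E_{j-1}(M)\bigr)\to0.\tag{3}$$

First take $M=\bar R$. By Step 3 and (3), the module $E_c(\bar R)$ is finite over $k[\zeta_1,\dots,\zeta_c]$, and every $\zeta_j$ acts nilpotently on it. So the complex of $\bar R$-modules $X=\mathrm{RHom}_R(\bar R,N_c)$ has finite-dimensional total cohomology.

Next take $M=S$, which is an $\bar R$-module. Adjunction gives
$$E_c(S)\cong\mathrm{Ext}^*_{\bar R}(S,X).$$
This isomorphism is $P$-linear, because a cocycle in $B$ acts on $S$ by the inflation of the action of its reduction in $\bar B$. The right side is finite over $P$ by Step 1.

Suppose $E_j(S)$ is finite over $T$. By (3), so is $E_{j-1}(S)/\zeta_jE_{j-1}(S)$. Since $E_{j-1}(S)$ is bounded below, the graded Nakayama lemma shows that it too is finite over $T$. Descending induction shows that $\mathrm{Ext}^*_R(S,S)$ is finite over $T$. This proves Theorem D. ∎

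**Remark.** Theorem D fails in characteristic $0$. Take $Z=k[z]/(z^2)$, purely even, and
$$R=Z\langle a,b\rangle/(a^2,\ b^2,\ ab+(1+z)ba).$$
Then $\bar R$ is an exterior algebra, which satisfies (Fg). The algebra $\mathrm{Ext}^*_R(Z,Z)$ is the quantum plane over $Z$ with parameter $1+z$. In characteristic $0$, its central elements of positive degree are divisible by $z$. It is therefore not finite over its centre, and $R$ fails (Fg).

**Proof of Theorem C.** Let $e\in K$ be the primitive idempotent with $\varepsilon(e)=1$. Then $Z=eK$ is the coordinate ring of a connected finite group scheme. It is a truncated polynomial algebra, hence a complete intersection.

By the Nichols–Zoeller theorem, $eH$ is free over $Z$, and its closed fibre is $H/K^+H$. Lemma 1 and Theorem D show that $eH$ satisfies (Fg). Since $\mathrm{Ext}^*_H(k,M)=\mathrm{Ext}^*_{eH}(k,eM)$, the Hopf algebra $H$ has fgc.

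In characteristic $0$ we have $Z=k$, so $eH=H/K^+H$ and the conclusion is immediate. ∎

## 4. Braided categories

Write $c^2_{X,Y}=c_{Y,X}c_{X,Y}$ for the double braiding. The object $X$ *centralizes* $Y$ if $c^2_{X,Y}=1$. It is *transparent* if it centralizes every object. We write $\ell(X)$ for the length of $X$ and suppress associators.

**Lemma 3.** *Let $\mathcal C$ be a pointed braided finite tensor category. Let $z$ be a nonzero natural transformation that vanishes on simple objects and is of one of the following types.*

*(a) $z_X:X\to X$, with $z^p=0$ and, for some $\lambda\in\{0,1\}$,*
$$z_{X\otimes Y}=z_X\otimes1+1\otimes z_Y+\lambda\,z_X\otimes z_Y.$$

*(b) $p>2$, $\mathcal C$ contains a transparent copy of $\mathrm{sVec}$, and $z_X:X\to\Pi\otimes X$, with*
$$z_{X\otimes Y}=z_X\otimes1+(c_{X,\Pi}\otimes1)(1\otimes z_Y).$$

*Then $\mathcal C'=\{X:z_X=0\}$ is a proper tensor subcategory containing all simple objects. If $\mathcal C'$ has fgc, so does $\mathcal C$.*

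*Proof.* The subcategory $\mathcal C'$ is closed under subquotients and tensor products. Naturality for evaluation maps shows that it is closed under duals.

In case (a), let an ordinary algebra $R$ present $\mathcal C$. Then $z$ is a central element of $R$. Put $Z=k[z]/(z^p)$.

In case (b), let a superalgebra $R$ present $\mathcal C$. Taking $X=\Pi$ gives $z_{\Pi\otimes Y}=-1_\Pi\otimes z_Y$. By the sign rule, this says that $z$ is multiplication by an odd supercentral element of $R$. Such an element has square zero. Put $Z=k[z]/(z^2)$.

In both cases $R/zR$ presents $\mathcal C'$. By Lemma 1 and Theorem D, it suffices to prove that projective objects are free over $Z$. We construct a function $n\ge0$ on objects, additive on direct sums, such that:

1. $n(X)=0$ if and only if $X$ is free over $Z$;
2. $n(X\otimes Y)\le n(X)n(Y)$, and $n(X\otimes\gamma)=n(X)$ for simple $\gamma$;
3. $n(X)<\ell(X)$ for some $X$.

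In case (a), integrality gives an exact faithful functor $F:\mathcal C\to\mathrm{Vec}$ with natural isomorphisms $F(X\otimes Y)\cong FX\otimes FY$ [EO, 2.6]. These isomorphisms are $Z$-linear for the Hopf algebra structure
$$\Delta z=z\otimes1+1\otimes z+\lambda z\otimes z.$$
Also $\dim FX=\ell(X)$. Let $n(X)$ be the dimension of the nonfree part of the $Z$-module $FX$. Property 1 holds because $F$ detects the condition $\ker z=\mathrm{im}\,z^{p-1}$. Property 2 holds because tensor products with free modules are free and $F\gamma$ is the trivial module. For property 3, choose $X_0$ and $v\in FX_0$ with $zv\ne0=z^2v$. Then
$$z^{p-1}v^{\otimes(p-1)}=(p-1)!\,(zv)^{\otimes(p-1)}\ne0,$$
so $F(X_0^{\otimes(p-1)})$ has a free summand.

In case (b), let $n(X)$ be the length of the homology $\ker z/\mathrm{im}\,z$ of $X$. Properties 1 and 3 are immediate. Property 2 is the Künneth formula, which holds because $\otimes$ is exact in each variable.

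Now let $Q$ be projective and take $X$ as in property 3. A composition series of $X$ filters $Q\otimes X$ with projective quotients $Q\otimes\gamma$, so this filtration splits. Hence
$$\ell(X)\,n(Q)=n(Q\otimes X)\le n(Q)\,n(X),$$
which forces $n(Q)=0$. ∎

Every integral symmetric fusion category has the form $\mathrm{Rep}(G,u)$ [Os], [EG1, Proposition 3.2]. Here $G$ is a linearly reductive finite group scheme. The central element $u$ satisfies $u^2=1$ and defines the signs in the braiding. By Nagata's theorem, the identity component $G^\circ$ is diagonalizable.

**Lemma 4 (de-equivariantization).** *Let $\mathcal B$ be a braided finite tensor category whose semisimple objects form a subcategory $\mathrm{Rep}(G,u)$. Let $N\ni u$ be a normal subgroup scheme such that $A=\mathcal O(G/N)$ is transparent in $\mathcal B$. Then the $A$-modules in $\mathcal B$ form a braided finite tensor category $\mathcal B_A$ whose semisimple objects form $\mathrm{Rep}(N,u)$. If $\mathcal B_A$ has fgc, so does $\mathcal B$.*

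*Proof.* Since $A$ is commutative and transparent, $\mathcal B_A$ is braided under $\otimes_A$. A simple $A$-module is a quotient of $A\otimes a$ for some simple object $a$. It therefore lies in the semisimple category $\mathrm{Rep}(G,u)_A=\mathrm{Rep}(N,u)$, and is a summand of a free module. So all $A$-modules are flat. Being cokernels of maps between free modules, they also have duals.

Put $\Phi M=A\otimes M$. A retraction $A\to\mathbf 1$ of the unit induces a map
$$t:\mathrm{Ext}^*_{\mathcal B_A}(A,\Phi M)=\mathrm{Ext}^*_{\mathcal B}(\mathbf 1,A\otimes M)\to\mathrm{Ext}^*_{\mathcal B}(\mathbf 1,M).$$
It satisfies $t(\Phi(m)x)=m\,t(x)$ for $x\in E=\mathrm{Ext}^*_{\mathcal B_A}(A,A)$, and $t(1)=1$. So every submodule $L\subset\mathrm{Ext}^*_{\mathcal B}(\mathbf 1,M)$ is recovered as $t(\Phi(L)E)$. The ascending chain condition therefore descends. ∎

**Lemma 5.** *Every finite-dimensional local quasitriangular Hopf algebra $H$ has fgc.*

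*Proof.* Hopf quotients of $H$ are again local and quasitriangular. By Theorem C and induction on dimension, it suffices to find a nontrivial central Hopf subalgebra when $H\ne k$.

The Hopf algebra $A=H^*$ has coradical $k$. Let $A'$ be a maximal proper Hopf subalgebra. Choose $x\notin A'$ of least coradical filtration degree, with $\varepsilon(x)=0$. Then
$$\Delta x\in x\otimes1+1\otimes x+A'^+\otimes A'^+.$$
The subalgebra generated by $A'$ and $x$ is a sub-bialgebra, hence a Hopf subalgebra, hence all of $A$.

Let $\sigma$ be the coquasitriangular form of $A$. For $a\in A'$,
$$ax=\sigma(x_{(1)},a_{(1)})\,x_{(2)}a_{(2)}\,\sigma^{-1}(x_{(3)},a_{(3)})\in xa+A'^+,$$
since the only term of the iterated coproduct with $x_{(2)}\notin A'$ is $1\otimes x\otimes1$. Thus $AA'^+$ is a Hopf ideal. By Nichols–Zoeller, the quotient $\bar A$ has dimension $\dim A/\dim A'>1$.

Consider the two algebra maps $A\to\bar A\otimes A$ given by $b\mapsto\bar b_{(1)}\otimes b_{(2)}$ and $b\mapsto\bar b_{(2)}\otimes b_{(1)}$. They agree on $A'$ and on $x$, so they are equal. This says that $\bar A^*$ is central in $H$. ∎

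### Proof of Theorem A

Let $\mathcal B$ be as in the theorem.

**Step 1. We may assume that all simple objects centralize one another** (compare [Yu, Proposition 5.30]).

Let $\mathcal E$ be the fusion category of semisimple objects that centralize every simple object. Suppose that $x,y$ are simple and $0\ne e\in\mathrm{Ext}^1(\mathbf 1,x)$. Naturality gives $(c^2_{x,y}-1)(e\otimes1_y)=0$. Hence $\varphi e=0$, where
$$\varphi=\bigl((c^2_{x,y}-1)\otimes1\bigr)(1\otimes\mathrm{coev}_y):x\to x\otimes y\otimes y^*.$$
The target is semisimple, so $\varphi$ is zero or split injective. Since $e\ne0$, it is zero. Thus $x\in\mathcal E$.

Now let $a\in\mathcal E$ and $b\notin\mathcal E$ be simple. No simple summand of $b\otimes a^*$ lies in $\mathcal E$, so
$$\mathrm{Ext}^1(a,b)=\mathrm{Ext}^1(\mathbf 1,b\otimes a^*)=0.$$
Dually, $\mathrm{Ext}^1(b,a)=0$. The objects with all composition factors in $\mathcal E$ therefore form a tensor subcategory that is a union of blocks. We replace $\mathcal B$ by this subcategory and write $\mathcal E=\mathrm{Rep}(G,u)$.

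**Step 2. We may assume that $\mathcal B$ is pointed.**

Put $N=G^\circ\langle u\rangle$. Then $N$ is diagonalizable and $G/N$ is a constant group. By Lemma 4, it suffices to show that $A=\mathcal O(G/N)$ is transparent.

For any $Y$, the object $A\otimes Y$ has two $A$-actions: multiplication $\mu$, and $\mu\circ c^2_{A,A\otimes Y}$. They commute, because $A$ is commutative and centralizes itself. So $A\otimes A$ acts on $A\otimes Y$.

Let $e:\mathbf 1\to A\otimes A$ be the characteristic function of the diagonal of $G/N$. The two actions agree exactly when $e$ acts as the identity. The functor $Y\mapsto(1-e)(A\otimes Y)$ is exact and vanishes on simple objects, so it is zero. Thus the two actions always agree. Restricting to $A\otimes\mathbf 1\otimes Y$ gives $c^2_{A,Y}=1$.

**Step 3. We may assume that $\mathcal E$ is transparent and equals $\mathrm{Vec}$ or $\mathrm{sVec}$.**

Suppose an invertible object $\gamma$ is not transparent. Write $c^2_{\gamma,Y}=1_\gamma\otimes g_Y$. Then $g$ is a nontrivial tensor automorphism of the identity functor. It is the identity on simple objects, so it is unipotent and has $p$-power order.

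Replace $g$ by a power of order $p$. Then $z=g-1$ satisfies Lemma 3(a) with $\lambda=1$, and we pass to the subcategory where $z$ vanishes. This lowers the Frobenius–Perron dimension of the category, which is a positive integer. After finitely many repetitions, $\mathcal E$ is transparent. Now apply Lemma 4 with the normal subgroup $\langle u\rangle$.

**Step 4. We may assume that $\mathcal B$ is symmetric.**

Otherwise, choose a nontransparent object $X$ of least length. Choose a simple subobject $i:a\to X$ and a simple quotient $\pi:X\to b$. Tensoring with $b^{-1}$, we may assume $b=\mathbf 1$.

Both $\ker\pi$ and $X/a$ are transparent. Hence there is a unique natural transformation $z_Y:Y\to a\otimes Y$ with
$$c^2_{X,Y}-1=(i\otimes1)\,z_Y\,(\pi\otimes1).$$
It is nonzero, and it vanishes on simple objects because they are transparent. The hexagon axioms give
$$c^2_{X,Y\otimes Y'}-1=(c^2_{X,Y}-1)\otimes1+(c_{Y,X}\otimes1)\bigl(1\otimes(c^2_{X,Y'}-1)\bigr)(c_{X,Y}\otimes1).$$
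By naturality of the braiding in $i$ and $\pi$, this becomes
$$z_{Y\otimes Y'}=z_Y\otimes1+(c_{Y,a}\otimes1)(1\otimes z_{Y'}).$$

If $a=\Pi$, Lemma 3(b) applies. If $a=\mathbf 1$, then $z$ is nilpotent and each $z^{p^m}$ satisfies the same identity. The last nonzero such power satisfies Lemma 3(a) with $\lambda=0$. In either case we pass to a proper tensor subcategory with the same simple objects. Finitely many repetitions make $\mathcal B$ symmetric.

**Step 5. The symmetric case.**

If $p>2$, an integral symmetric finite tensor category with the Chevalley property is equivalent to $\mathrm{Rep}(\mathcal G,u)$ for a finite supergroup scheme $\mathcal G$ [EG1]. This is a union of blocks of the category of $\mathcal G$-supermodules, which has fgc by [Dr].

If $p=2$, such a category is the representation category of a finite-dimensional triangular Hopf algebra [EG2, Theorem 2.1]. Our category has only one simple object, so this Hopf algebra is local, and Lemma 5 applies. ∎

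Integrality was needed only for the symmetric fusion category $\mathcal E$ of Step 1. That category is automatically integral when $p\le3$ [Os]. So in characteristics $2$ and $3$, Theorem A holds without the integrality hypothesis.

## 5. Proof of Theorem B

The augmentation ideals of $H$ and $H^*$ are nilpotent. This persists under field extension, and fgc descends along field extensions. So we may assume that $k$ is algebraically closed.

Suppose $k$ has characteristic $p>0$. If $p=2$, forget the parity grading. The Drinfeld double $D$ of $H$ is a finite-dimensional quasitriangular Hopf superalgebra. It contains $H$ and a copy $H'$ of $H^*$, up to taking opposites, and multiplication $H\otimes H'\to D$ is bijective.

Let $V$ be a simple $D$-module. Since $H'$ is local, $V$ contains a nonzero homogeneous $H'$-invariant vector. Up to parity shift, $V$ is therefore a quotient of $D\otimes_{H'}k$. As an $H$-module this is $H$, which has a unique maximal submodule. So $D\otimes_{H'}k$ has a unique simple $D$-quotient. The trivial module is such a quotient, so $V$ is trivial up to parity.

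The category of $D$-modules is thus pointed and braided, and it has fgc by Theorem A. Since $D$ is free over $H$,
$$\mathrm{Ext}^*_H(k,M)\cong\mathrm{Ext}^*_D\bigl(k,\mathrm{Hom}_H(D,M)\bigr).$$
This module is Noetherian over $\mathrm{Ext}^*_D(k,k)$, which acts through $\mathrm{Ext}^*_H(k,k)$. Hence $H$ has fgc.

In characteristic $0$, filter $H$ by powers of its augmentation ideal. The associated graded Hopf superalgebra is primitively generated and finite-dimensional. By Milnor–Moore, it is an exterior algebra on odd generators. Its cohomology is a polynomial ring concentrated in even parity, so the May spectral sequence collapses and $\mathrm{Ext}^*_H(k,k)$ is Noetherian. Every module has trivial composition factors, so $H$ has fgc.

Finally, let $H=\bigoplus_{i\ge0}H_i$ be finite-dimensional with $H_0=k$. Whether or not the grading carries Koszul signs, the augmentation ideals of $H$ and $H^*$ are nilpotent for degree reasons. This gives the last assertion of Theorem B. ∎
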